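\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\conj}{conj}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Area}{Area}
\newcommand{\T}{\mathcal T}

\begin{document}
\title[The sharp conjugate radius bound]{The sharp conjugate radius bound for open three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complete noncompact Riemannian three-manifold with scalar curvature at least $6$ has conjugate radius at most $\pi/\sqrt3$, with equality exactly when its universal cover is the round cylinder $S^2(1/\sqrt3)\times\mathbb R$. This proves Gromov's conjecture in dimension three. The main step holds in all dimensions and needs no curvature assumption: if the conjugate radius is at least $a$, then every homotopically nontrivial two-sphere has area at least $4a^2/\pi$.
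\end{abstract}
\maketitle

\section{Introduction}

Green's inequality \cite{Green} bounds the conjugate radius of a closed $n$-manifold with $\Scal_g\ge n(n-1)$ by $\pi$. Shen \cite{Shen} conjectured that the strict bound holds on complete noncompact manifolds. Gromov \cite{Gromov} predicted the optimal constant for such manifolds,
\begin{equation}\label{eq:gromov}
\conj(M,g)\le\pi\sqrt{(n-2)/n},
\end{equation}
which is the value on the round cylinder $S^{n-1}\times\mathbb R$ of scalar curvature $n(n-1)$.

The bound $\pi$ is known under additional assumptions on Ricci curvature, volume or spectrum \cite{Shen,BoZhu,Kwong,GeZhang}. C.~Li \cite{CLi} proved \eqref{eq:gromov} when $\Ric_g\ge0$, and R.~Li \cite{RLi} obtained a sharp four-dimensional analogue for bi-Ricci curvature. For open three-manifolds with only $\Scal_g\ge6$, Richard \cite{Richard} bounded the injectivity radius by $2\pi/3$. Ge and Li \cite{GeLi} proved the same bound for the conjugate radius, and left the optimal constant open.

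Here $\conj(M,g)$ is the infimum of the lengths of geodesic segments with conjugate endpoints, and manifolds are smooth, connected and without boundary. Our main result is the following.

\begin{theorem}\label{thm:main}
If $(M^3,g)$ is complete and noncompact with $\Scal_g\ge6$, then
\[
\conj(M,g)\le\frac{\pi}{\sqrt3}.
\]
Equality holds if and only if the universal cover of $(M,g)$ is isometric to $S^2(1/\sqrt3)\times\mathbb R$.
\end{theorem}

This is \eqref{eq:gromov} for $n=3$, together with its equality case. Through the universal cover it also applies to closed three-manifolds with infinite fundamental group. We do not prove \eqref{eq:gromov} for $n\ge4$; our argument is specific to two-spheres.

The constant $2\pi/3$ in \cite{Richard,GeLi} comes from a diameter estimate for stable surfaces, which is itself optimal \cite{HXZ}. We use their area instead.

\begin{theorem}\label{thm:area}
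Let $(M,g)$ be a complete manifold of any dimension with $\conj(M,g)\ge a>0$. Let $F:S^2\to M$ be a smooth map whose area, counted with multiplicity, is less than $4a^2/\pi$. Then $F$ is null-homotopic. Moreover, $F_*[S^2]=0$ in the integral homology of the open $a$-neighborhood of $F(S^2)$.
\end{theorem}

The round $S^2$ and a line in $\mathbb{CP}^m$ show that the constant is optimal. We record two further consequences. The first replaces the injectivity radius bound $2\pi/n$ of \cite{Gromov,Richard} by the sharp one, answering a question in \cite{Richard} for closed manifolds.

\begin{corollary}\label{cor:torus}
Let $3\le n\le7$ and $r_n=\sqrt{2/(n(n-1))}$. Let $(M^n,g)$ be closed and oriented, with $\Scal_g\ge n(n-1)$ and a map of nonzero degree to $S^2\times T^{n-2}$. Then $\conj(M,g)\le\pi r_n$, with equality if and only if the universal cover is $S^2(r_n)\times\mathbb R^{n-2}$.
\end{corollary}

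The second is Pu's inequality \cite{Pu} when $\iota$ is an isometric involution. For general involutions, Berger \cite{Berger} proved it with a non-optimal constant; see also \cite[Section~6]{CrokeKatz} and \cite{DH}.

\begin{corollary}\label{cor:berger}
If a Riemannian two-sphere admits a continuous self-map $\iota$ with $d(x,\iota(x))\ge\rho>0$ for all $x$, then its area is at least $4\rho^2/\pi$.
\end{corollary}

To prove Theorem~\ref{thm:area}, we show that a sphere of area less than $4a^2/\pi$ can be swept out by loops shorter than $2a$, provided that loops may merge along theta graphs with edges shorter than $a$. Such a sweepout is constructed with the Ricci flow, and it can be coned off in $M$ by the exponential map. Tree-like slicings with a non-sharp constant appear in work of Liokumovich \cite{Liokumovich}, and our formulation is modeled on the tangles of Robertson and Seymour \cite{RS}. Following a width along the Ricci flow is an idea of Perelman and of Colding--Minicozzi; see \cite{CM}. For Theorem~\ref{thm:main} we apply Theorem~\ref{thm:area} to distant $\mu$-bubbles, following the scheme of \cite{Richard,GeLi}. The equality case also uses ideas of Bray--Brendle--Neves \cite{BBN} and J.~Zhu \cite{Zhu23}.

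\section{Proof of the area estimate}

In this section $\Sigma$ is an oriented two-sphere with a smooth metric $h$, Gaussian curvature $K$ and length functional $\ell$. Paths and loops are Lipschitz, $\bar\sigma$ is the reverse of $\sigma$, and juxtaposition means concatenation. Along a unit-speed geodesic, $\nu$ is the positively oriented unit normal and $I(\varphi)=\int(\varphi'^2-K\varphi^2)\,ds$. Homology has integer coefficients and may be computed with compactly supported integral currents.

The distance between two loops is the infimum of their uniform distance over orientation-preserving bi-Lipschitz changes of parameter. Loops of length at most a given constant form a compact pseudometric space. For smooth $f$ and large $C$, lower semicontinuity of the weighted lengths $\int(C\pm f)\,ds$ gives
\begin{equation}\label{eq:strict}
\gamma_j\to\gamma,\quad\ell(\gamma_j)\to\ell(\gamma)
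\quad\Longrightarrow\quad
\int_{\gamma_j}f\,ds\to\int_\gamma f\,ds.
\end{equation}
A \emph{homotopy} of loops is a family that is continuous in the uniform topology and has continuous length. By \eqref{eq:strict}, this notion depends only on the conformal class of $h$. Changes of parameter or base point are realized by homotopies. So is Birkhoff's process, which deforms a finely subdivided curve to its inscribed geodesic polygon without increasing length.

A \emph{filling} of a loop $\gamma$ is an integral two-current $D$ in $\Sigma$ with $\partial D=\gamma$, that is, a choice of winding number function on $\Sigma\setminus\gamma$. Two fillings differ by an integer multiple of $[\Sigma]$. The geodesic interpolation between two nearby loops of bounded length has small mass. Hence a filling of one loop determines a unique filling of the other such that the difference has small mass. Nearby loops will always carry these corresponding fillings, and fillings are transported along homotopies in the same way.

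\begin{definition}
Fix $\rho>0$. A loop is \emph{short} if its length is less than $2\rho$. A \emph{theta} is a triple of paths $(\sigma_1,\sigma_2,\sigma_3)$ with a common initial point and a common terminal point. It is \emph{short} if each $\sigma_i$ has length less than $\rho$. A set $\T$ of short filled loops is \emph{$\rho$-closed} if
\begin{enumerate}
\item[(a)] it contains the constant loops with the zero filling;
\item[(b)] it is invariant under homotopy through short loops;
\item[(c)] for every short theta, if $(\sigma_1\bar\sigma_2,D)$ and $(\sigma_2\bar\sigma_3,D')$ belong to $\T$, then so does $(\sigma_1\bar\sigma_3,D+D')$.
\end{enumerate}
We call $(\Sigma,h)$ \emph{$\rho$-reducible} if every $\rho$-closed set contains the constant loops with the filling $[\Sigma]$.
\end{definition}

Equivalently, a constant loop with filling $[\Sigma]$ can be obtained from (a) by finitely many applications of (b) and (c).

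Two nearby short loops are \emph{equivalent} if, for every $\rho$-closed set and every pair of corresponding fillings, either both belong to the set or neither does. A loop is \emph{taut} if, up to parametrization, it is a closed geodesic of length $2\rho$ with $\int K\,ds\le2\pi^2/\rho$.

\begin{lemma}\label{lem:local}
Let $\gamma$ be a loop of length at most $2\rho$ which is not taut. Then there are short loops arbitrarily close to $\gamma$, and all short loops sufficiently close to $\gamma$ are equivalent.
\end{lemma}

\begin{proof}
Give $\gamma$ constant speed, and let $P$ be the polygon inscribed in $\gamma$ for a fine subdivision. A short loop close to $\gamma$ is homotopic through short loops to a polygon whose vertices are close to those of $P$. This homotopy stays near $\gamma$, so it respects corresponding fillings. It therefore suffices to compare short polygons near $P$.

Suppose that $\gamma$ is not a closed geodesic of length $2\rho$. Then $P$ is short for suitable, arbitrarily fine subdivisions. Indeed, if $\ell(\gamma)=2\rho$, we place a point where $\gamma$ is not locally minimizing inside one of the arcs. All polygons near $P$ are then homotopic to $P$ through short polygons, and we are done.

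Otherwise $\gamma$ is a closed geodesic of length $2\rho$ with $\int_\gamma K\,ds>2\pi^2/\rho$. Let $\psi_\tau(s)=\sin(\pi(s-\tau)/\rho)$ on $[\tau,\tau+\rho]$, extended by zero. As in Green's argument,
\[
\int_0^{2\rho}I(\psi_\tau)\,d\tau=\pi^2-\frac\rho2\int_\gamma K\,ds<0.
\]
Hence $\gamma=\alpha\beta$, where $\ell(\alpha)=\ell(\beta)=\rho$, and $I(\varphi)<0$ for a smooth $\varphi$ supported in the interior of $\alpha$. Include the endpoints of $\alpha$ among the vertices. In exponential coordinates at the vertices, let $e$ be the vector given by the values of $\varphi\nu$. Length is a smooth function of the vertices with a critical point at $P$. Its second derivative in the direction $e$ is at most $I(\varphi)$, since inscribing a polygon does not increase length.

Consider a box $\{ue+z:|u|\le u_0,\ z\perp e,\ |z|\le z_0\}$. Choosing first $u_0$ and then $z_0$ small, we arrange that length is strictly concave in $u$ on the box, and that all polygons $\pm u_0e+z$ are short. From any short polygon in the box we can move $u$ to $u_0$ or to $-u_0$ without increasing length, and then move $z$ to $0$. It remains to show that the polygons $\pm u_0e$ are equivalent.

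Write the polygon $ue$ as $\alpha_u\beta$, with corresponding fillings $D_u$, and abbreviate $\pm u_0$ to $\pm$. Then $\ell(\alpha_u)\le\rho$ and $\ell(\alpha_\pm)<\rho$. The filled loops $(\alpha_+\bar\alpha_u,D_+-D_u)$ are all short. For $u=u_0$ the loop retracts along itself to a constant loop with zero filling. Thus $(\alpha_+\bar\alpha_-,D_+-D_-)$ belongs to every $\rho$-closed set, and the same holds with the signs exchanged.

Now transfer a small initial piece of $\beta$ to both $\alpha_+$ and $\alpha_-$. This gives a short theta $(\alpha_+',\alpha_-',\bar\beta')$. Retracting the doubled piece deforms $\alpha'_\pm\bar\alpha'_\mp$ to $\alpha_\pm\bar\alpha_\mp$ through short loops. By (c), the loops $\alpha_+\beta$ and $\alpha_-\beta$ are equivalent.
\end{proof}

\begin{lemma}\label{lem:flow}
Let $h_t$ solve $\partial_th_t=-2K_th_t$ on $\Sigma$ for small $t\ge0$. Let $\rho(t)$ be a smooth positive function with $\rho'(0)<-\pi^2/\rho(0)$. If $(\Sigma,h_0)$ is not $\rho(0)$-reducible, then $(\Sigma,h_t)$ is not $\rho(t)$-reducible for small $t>0$.
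\end{lemma}

\begin{proof}
Put $\rho=\rho(0)$, $K=K_0$ and $c=-\rho'(0)>\pi^2/\rho$. We say \emph{$t$-short} for short with respect to $h_t$ and $\rho(t)$. Let $\T$ be a $\rho$-closed set for $h_0$ which omits the constant loops with filling $[\Sigma]$. We extend $\T$ to a $\rho(t)$-closed set for $h_t$ with the same property.

\smallskip\noindent\emph{Step 1: the extension.}
Let $\mathcal K$ be the compact set of limits of sequences $\gamma_j$ such that $\gamma_j$ is $t_j$-short but not $0$-short, with $t_j\downarrow0$. Uniformly on loops of bounded length,
\[
\ell_t(\gamma)=\ell_0(\gamma)-t\int_\gamma K\,ds+O(t^2).
\]
So these sequences satisfy $\ell_0(\gamma_j)\to2\rho$ and $\liminf\int_{\gamma_j}K\,ds\ge2c$. Every loop in $\mathcal K$ therefore has length at most $2\rho$, and by \eqref{eq:strict} none is taut.

By Lemma~\ref{lem:local} and compactness, there is a small $\varepsilon>0$ such that the $0$-short loops within distance $2\varepsilon$ of any one element of $\mathcal K$ are equivalent. Let $U$ be the open $\varepsilon$-neighborhood of $\mathcal K$. Call a loop \emph{admissible} if it is $t$-short for some $t\in[0,t_*]$. For $t_*>0$ small, every admissible loop is $0$-short or lies within $\varepsilon/2$ of $\mathcal K$.

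An admissible filled loop in $U$ is \emph{good} if the $0$-short loops at distance less than $\varepsilon$ from it belong to $\T$. Such loops exist and are equivalent to one another, so goodness is locally constant on $U$. An admissible filled loop outside $U$ is \emph{good} if it belongs to $\T$. For all $0$-short loops, goodness is thus membership in $\T$. Since admissible loops near the complement of $U$ are $0$-short, (b) implies that
\begin{equation}\label{eq:good}
\text{goodness is constant along homotopies of admissible loops.}
\end{equation}
Let $\T_t$ consist of the good $t$-short filled loops. It satisfies (a) and (b), and omits the constant loops with filling $[\Sigma]$. We must prove (c) for small $t$.

\smallskip\noindent\emph{Step 2: a limiting theta.}
Suppose that (c) fails for $t_j$-short thetas with $t_j\downarrow0$. After reparametrizing and taking a subsequence, their edges converge uniformly to paths $\sigma_1,\sigma_2,\sigma_3$ of length at most $\rho$. Subdivide each $\sigma_i$ finely, so that its inscribed polygon has length less than $\rho$ unless $\sigma_i$ is a geodesic of length $\rho$. Using these subdivisions, replace the $j$th theta by its inscribed $h_{t_j}$-polygons. By \eqref{eq:good}, property (c) still fails.

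Let $z_j$ be the list of vertices of this theta, including the two common endpoints. Then $z_j\to z_\infty$. Write $f_i(z,t)$ for the $h_t$-length of the $i$th polygonal edge, and put $J=\{i:f_i(z_\infty,0)=\rho\}$. For $i\in J$ the function $f_i$ is smooth near $(z_\infty,0)$, and at that point
\[
\partial_tf_i=-k_i,\qquad k_i:=\int_{\sigma_i}K\,ds.
\]
Let $df_i$ denote its differential in $z$ there.

Suppose that some vector $V$ satisfies $df_i(V)+k_i<c$ for all $i\in J$. In local coordinates, follow the path $(z_j+uV,t_j-u)$ for $0\le u\le t_j$. For large $j$, the quantity $f_i-\rho(t)$ decreases along this path if $i\in J$, and stays negative by continuity if $i\notin J$. The theta is therefore $(t_j-u)$-short throughout, and $0$-short at the end. By \eqref{eq:good}, this contradicts (c) for $\T$.

Hence no such $V$ exists. By the separation theorem for convex sets, there are weights $w_i\ge0$, $i\in J$, with
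\begin{equation}\label{eq:weights}
\sum w_i=1,\qquad\sum w_i\,df_i=0,\qquad\sum w_ik_i\ge c>\frac{\pi^2}{\rho}.
\end{equation}
In Step 3 we deduce that
\begin{equation}\label{eq:claim}
\begin{gathered}
\text{no loop of the theta $z_\infty$ is taut, and}\\
\text{there are $0$-short thetas arbitrarily close to $z_\infty$.}
\end{gathered}
\end{equation}
This will finish the proof. Indeed, fix a $0$-short theta very close to $z_\infty$. By Lemma~\ref{lem:local} and the definition of goodness, for large $j$ a filled loop of $z_j$ is good exactly when the corresponding filled loop of this theta belongs to $\T$. Again (c) would fail for $\T$.

\smallskip\noindent\emph{Step 3: proof of \eqref{eq:claim}.}
Let $x,y$ be the endpoints of $z_\infty$. For $i\in J$, let $e_i$ and $e_i^*$ be the initial and terminal unit velocities of $\sigma_i$. If $x$ and $y$ move with velocities $\xi$ and $\eta$, then $df_i=\langle e_i^*,\eta\rangle-\langle e_i,\xi\rangle$. Thus
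\[
\sum w_ie_i=0,\qquad\sum w_ie_i^*=0.
\]

\emph{Case 1: there are three positive weights and the $e_i$ are distinct.}
No two of the $e_i$ are opposite, since the third would then equal one of them. Every loop of the theta has a corner at $x$, so none is taut.

The relation $\sum w_ie_i=0$ determines all inner products $\langle e_i,e_j\rangle$ from the weights, and likewise for the $e_i^*$. Hence there is a linear isometry $B:T_x\Sigma\to T_y\Sigma$ with $Be_i=e_i^*$ for all $i$. Put $\chi(s)=1$ if $B$ preserves orientation, and $\chi(s)=\cos(\pi s/\rho)$ otherwise. For $\xi\in T_x\Sigma$, the fields
\[
\langle\xi,e_i\rangle\sigma_i'+\langle\xi,\nu_i(0)\rangle\chi\nu_i
\]
all equal $\xi$ at $x$ and $B\xi$ at $y$. They generate a variation of the theta in which each edge length has zero first derivative. The second derivative of $\sum w_i\ell_0(\sigma_i)$ is $\sum w_i\langle\xi,\nu_i(0)\rangle^2I_i(\chi)$, where $I_i$ is the index form of $\sigma_i$. The endpoint accelerations cancel by \eqref{eq:weights}.

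Summing over an orthonormal basis of $T_x\Sigma$ gives $\sum w_iI_i(\chi)$. If $\chi=1$, this equals $-\sum w_ik_i<0$. Otherwise we add the second derivative for the fixed-endpoint variation with fields $\sin(\pi s/\rho)\nu_i$. The total is
\[
\sum w_i\Bigl(I_i\bigl(\cos\tfrac{\pi s}\rho\bigr)+I_i\bigl(\sin\tfrac{\pi s}\rho\bigr)\Bigr)
=\frac{\pi^2}\rho-\sum w_ik_i<0.
\]
In either case, one of these variations has weighted second derivative $Q<0$. The triples $(\langle e_i,\xi\rangle)_i$ fill the plane orthogonal to $(w_i)_i$. We can therefore adjust the acceleration of $x$ so that all three edge lengths have second derivative $Q$. This produces the required $0$-short thetas.

\emph{Case 2: the $e_i$ with positive weight take at most two values.}
These values are opposite, and each carries total weight $1/2$. Geodesics of length $\rho$ with the same initial velocity coincide. After relabeling, $e_2=-e_1$ and $e_2^*=-e_1^*$, so $\gamma=\sigma_1\bar\sigma_2$ is a closed geodesic with $\int_\gamma K\,ds\ge2c$. If another loop of the theta is a closed geodesic of length $2\rho$, then $\sigma_3$ equals $\sigma_1$ or $\sigma_2$, and that loop is $\gamma$ up to orientation. So no loop is taut.

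Vary $\gamma$ with parameter $u$ along $\varphi\nu$, where $\varphi$ is $C^1$-close to $1$. Then $I(\varphi)<0$, so the varied loop is $0$-short for small $u\ne0$. Each half has zero first variation of length. Sliding the varied point $y$ along the loop by $O(u^2)$, we make the halves equally long, hence shorter than $\rho$.

It remains to choose the third edge. If $3\notin J$, any small smooth variation of it will do. If $\sigma_3$ equals $\sigma_1$ or $\sigma_2$, we vary it in the same way as that edge. Otherwise $e_3\ne\pm e_1$. A small change of $\varphi$ near the starting point then makes the first variation of $\ell_0(\sigma_3)$ nonzero, and we choose the sign of $u$ so that this length decreases. This proves \eqref{eq:claim}.
\end{proof}

\begin{proposition}\label{prop:reducible}
If $\Area(\Sigma,h)<4\rho^2/\pi$, then $(\Sigma,h)$ is $\rho$-reducible.
\end{proposition}

\begin{proof}
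By Hamilton \cite{Hamilton} and Chow \cite{Chow}, the Ricci flow $h_t$ starting at $h$ exists on $[0,T)$ with $T=\Area(\Sigma,h)/8\pi$, and $h_t/(2(T-t))$ converges smoothly to a metric of curvature one. The hypothesis says that $2\pi^2T<\rho^2$. Choose $\kappa>\pi^2$ with $2\kappa T<\rho^2$, and put
\[
\rho(t)=\sqrt{\rho^2-2\kappa t},\qquad\text{so that}\qquad\rho'(t)=-\frac{\kappa}{\rho(t)}<-\frac{\pi^2}{\rho(t)}.
\]

Consider the set of times at which $(\Sigma,h_t)$ is not $\rho(t)$-reducible. It is closed in $[0,T)$, because reducibility is witnessed by finitely many homotopies and thetas satisfying strict length inequalities. It contains no times near $T$. Indeed, $\rho(T)>0$, so for such times the parallels of the limiting metric form a homotopy of short loops, from a constant loop with filling $0$ to one with filling $[\Sigma]$. If the set were nonempty, it would have a largest element, contrary to Lemma~\ref{lem:flow}.
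\end{proof}

The next lemma replaces the contraction from a single point in \cite[Lemma~2.3]{GeLi}. We allow incomplete targets, which occur in the equality case.

\begin{lemma}\label{lem:cone}
Let $F:(\Sigma,h)\to(N,g)$ be smooth and $1$-Lipschitz. Let $\mathcal O\subset TN$ be an open, fiberwise star-shaped neighborhood of the zero section on which each $\exp_x$ is defined and nonsingular. Assume that for every path $\sigma$ in $\Sigma$ of length less than $\rho$, the path $F\circ\sigma$ lifts through $\exp_{F(\sigma(0))}$ to a path in $\mathcal O$ starting at $0$. If $\Area(\Sigma,h)<4\rho^2/\pi$, then $F_*[\Sigma]=0$ in $H_2(N)$.
\end{lemma}

\begin{proof}
The map $(x,v)\mapsto(x,\exp_xv)$ is a local diffeomorphism on $\mathcal O$. Hence the lift $\tilde\sigma$ is unique and depends continuously on $\sigma$. Let $v(\sigma)$ be its endpoint, and let $C(\sigma)$ be the current of the cone $(u,s)\mapsto\exp(u\tilde\sigma(s))$.

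Say that a short loop $\gamma$ \emph{closes} if $F\circ\gamma$ lifts to a loop in $\mathcal O\cap T_{F(\gamma(0))}N$ based at $0$. For any splitting $\gamma=\sigma_1\bar\sigma_2$ into paths shorter than $\rho$, this means that $v(\sigma_1)=v(\sigma_2)$. In that case the cone $C(\gamma)=C(\sigma_1)-C(\sigma_2)$ has boundary $F_\#\gamma$. Define
\[
\T=\{(\gamma,D):\gamma\text{ closes and }[F_\#D-C(\gamma)]=0\text{ in }H_2(N)\}.
\]
Properties (a) and (c) follow at once.

For (b), consider a homotopy of short loops. The lengths of the two pieces of a splitting are lower semicontinuous and have continuous sum, so a given splitting remains valid locally. The vectors $v(\sigma_1)$ and $v(\sigma_2)$ vary continuously and have the same image under a local diffeomorphism. Thus closing is an open and closed condition along the homotopy. For two sufficiently near loops of the homotopy which close, the image under $F$ of their geodesic interpolation lifts to a family of loops in $\mathcal O$. The cones over this family give a homology between the two cycles $F_\#D-C(\gamma)$. So the class of this cycle is constant.

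Thus $\T$ is $\rho$-closed. By Proposition~\ref{prop:reducible}, it contains a constant loop with filling $[\Sigma]$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:area}]
Add a small metric to $F^*g$ to obtain a metric $h$ of area less than $4a^2/\pi$ for which $F$ is $1$-Lipschitz. Let $N$ be the open $a$-neighborhood of $F(S^2)$. Let $\mathcal O$ consist of the $v\in TN$ with $|v|<a$ whose geodesic $\exp(uv)$, $0\le u\le1$, stays in $N$. The exponential map is nonsingular on $\mathcal O$. By Gauss's lemma, a path of length less than $a$ starting on $F(S^2)$ lifts to $\mathcal O$. Lemma~\ref{lem:cone} with $\rho=a$ gives the homological statement. Applying it to a lift of $F$ to the universal cover, and using the Hurewicz theorem, shows that $F$ is null-homotopic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torus}]
J.~Zhu \cite{Zhu20} proved that, under these hypotheses, the infimum of the areas of homotopically nontrivial two-spheres is at most $4\pi r_n^2$, with equality only if the universal cover is $S^2(r_n)\times\mathbb R^{n-2}$. By Theorem~\ref{thm:area}, this infimum is at least $4\conj(M,g)^2/\pi$. Finally, the product has conjugate radius $\pi r_n$.
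\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:berger}]
Every point of a short loop $\gamma$ is at distance less than $\rho$ from $\gamma(0)$. So $\iota(\gamma(0))$ does not lie on $\gamma$. Let $\T$ consist of the short filled loops whose winding number function vanishes at $\iota(\gamma(0))$. The value at this point is constant along homotopies of short loops and additive in (c). Hence $\T$ is $\rho$-closed. It omits the constant loops with filling $[\Sigma]$, so Proposition~\ref{prop:reducible} gives the bound.
\end{proof}

\section{Proof of the conjugate radius bound}

Passing to the universal cover changes neither the hypotheses of Theorem~\ref{thm:main} nor the conjugate radius. So from now on $(M^3,g)$ is complete, noncompact, simply connected and oriented, with $\Scal_g\ge6$. For a surface with outward normal $\nu$, we write $A$ for the second fundamental form and $H=\operatorname{tr}A$.

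Fix a smooth function $\zeta:\mathbb R\to[0,1]$ which is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$, and set
\[
m_L(t)=\frac{2\zeta(t)}{L-t},\qquad t<L.
\]
For a suitable constant $C\ge2$ and all $L\ge C$,
\begin{equation}\label{eq:potential}
\tfrac34m_L^2-|m_L'|\ge-\frac CL,\qquad
\tfrac34m_L^2-|m_L'|=\frac1{(L-t)^2}>0\quad\text{for }t\ge1.
\end{equation}
Also $m_L\to0$ smoothly on compact sets as $L\to\infty$.

\begin{lemma}\label{lem:bubble}
Let $r:M\to\mathbb R$ be smooth and proper with $|\nabla r|\le1$. Let $L_1,L_2\ge C$, and suppose that $R-L_1$, $R$ and $R+L_2$ are regular values in the range of $r$. Put $E_0=\{r<R\}$ and, on the band $\mathcal B=\{R-L_1<r<R+L_2\}$,
\[
\mu=m_{L_1}(R-r)-m_{L_2}(r-R).
\]
Then the functional
\[
\mathcal F(E)=\operatorname{Per}(E)+\int_{E\triangle E_0}|\mu|\,dV_g
\]
has a minimizer among sets with $E\triangle E_0\Subset\mathcal B$. Its boundary is a smooth closed surface with $H=\mu$, homologous in $\mathcal B$ to $\{r=R\}$. Each component $S$ is a sphere of diameter at most $2\pi/\sqrt6$, and
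\begin{equation}\label{eq:area}
\Area(S)\le\frac{4\pi}{3-C/\min(L_1,L_2)}.
\end{equation}
If $S$ is disjoint from $\{|r-R|\le1\}$, then $\Area(S)<4\pi/3$.
\end{lemma}

\begin{proof}
The function $\mu$ tends to $+\infty$ at the inner boundary of $\mathcal B$ and to $-\infty$ at the outer boundary. In view of its sign, $\mathcal F(E)=\operatorname{Per}(E)-\int(\chi_E-\chi_{E_0})\mu$ is Gromov's $\mu$-bubble functional. A smooth minimizer exists by \cite[Proposition~12]{ChodoshLi}; see also the proof of \cite[Lemma~2.4]{GeLi}. The first variation gives $H=\mu$. The second variation, the Gauss equation and $|A|^2\ge H^2/2$ give
\[
\int_S\bigl(|\nabla\varphi|^2+K\varphi^2\bigr)\ge\int_Sq\varphi^2,
\qquad q=3+\tfrac34\mu^2-|\nabla\mu|.
\]
By \eqref{eq:potential}, $q\ge3-C/\min(L_1,L_2)\ge2$ everywhere, and $q>3$ where $|r-R|\ge1$. Taking $\varphi=1$ shows that $S$ is a sphere with $\int_Sq\le4\pi$, which gives both area bounds. Finally, a closed connected surface with $-\Delta+K\ge c>0$ has diameter at most $2\pi/\sqrt{3c}$, by the Schoen--Yau estimate \cite{SchoenYau}; see \cite[Lemma~2.1]{GeLi}.
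\end{proof}

Fix $p\in M$. By \cite[Proposition~2.1]{GreeneWu}, there is a smooth proper function $r_p$ with $|\nabla r_p|\le1$ and $|2r_p-d(p,\cdot)|<1$. The following is the area version of \cite[Lemma~2.4]{GeLi}.

\begin{lemma}\label{lem:remote}
For every $\varepsilon>0$ there are embedded spheres $S$, arbitrarily far from $p$, with $[S]\ne0$ in $H_2(M\setminus\{p\})$ and $\Area(S)\le4\pi/3+\varepsilon$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:bubble} to $r_p$, with $L_1$, $L_2$ and $R-L_1$ large. In $M\setminus\{p\}$, the boundary of the minimizer is homologous to a small sphere about $p$. That sphere is nontrivial, since $H_3(M)=0$ and hence $H_3(M,M\setminus\{p\})$ injects into $H_2(M\setminus\{p\})$. So some component is nontrivial, and \eqref{eq:area} applies to it.
\end{proof}

The next two lemmas are needed only for the equality case. Call an embedded sphere \emph{extremal} if it has area $4\pi/3$ and every sufficiently small smooth normal graph over it has area at least $4\pi/3$. We find one by trapping $\mu$-bubbles in a compact set, as in \cite{Zhu23}.

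\begin{lemma}\label{lem:extremal}
If $\conj(M,g)=a=\pi/\sqrt3$, then $M$ contains an extremal sphere.
\end{lemma}

\begin{proof}
Note that $4a^2/\pi=4\pi/3$. We apply Lemma~\ref{lem:bubble} with fixed $r$ and $R$ to obtain a sequence of minimizers $E_j$, and we choose components $S_j$ of $\partial E_j$. There are two cases.

Suppose that $H_2(M)\ne0$. Take a closed connected embedded surface with nonzero class. Since $M$ is simply connected, this surface separates $M$, and both sides are unbounded. Smoothing half of its signed distance gives a proper surjection $r:M\to\mathbb R$ with $|\nabla r|\le1$, whose regular levels have nonzero class. Let $L_1,L_2\to\infty$, and choose $S_j$ with nonzero class in $H_2(M)$. Theorem~\ref{thm:area} and \eqref{eq:area} give
\begin{equation}\label{eq:limit}
\Area(S_j)\ge4\pi/3,\qquad\Area(S_j)\to4\pi/3.
\end{equation}

Suppose instead that $H_2(M)=0$. Take $r=r_p$, fix $L_1$ and $R$ with $R-L_1>a+1$, and let $L_2\to\infty$. The bands stay at distance greater than $a+1$ from $p$. Choose $S_j$ with nonzero class in $H_2(M\setminus\{p\})$. Theorem~\ref{thm:area} again gives $\Area(S_j)\ge4\pi/3$. For the upper bound, take $S$ as in Lemma~\ref{lem:remote}, outside the ball $B(p,2R+1)$. It bounds a compact region $W$, which must contain $p$, hence this ball, hence $E_0$. For large $j$, the region $W$ is a competitor. Since $\mu\to0$ uniformly on $W\setminus E_0$,
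\[
\limsup_j\Area(S_j)\le\limsup_j\mathcal F(W)=\Area(S)\le4\pi/3+\varepsilon.
\]
So \eqref{eq:limit} holds in this case too.

In both cases, the last statement of Lemma~\ref{lem:bubble} shows that $S_j$ meets $\{|r-R|\le1\}$. By the diameter bound, the $S_j$ lie in a fixed compact set. In the second case they also stay uniformly away from $\{r=R-L_1\}$. Indeed, suppose that the minimum of $r$ on $\partial E_j$ is close to this regular value. At a minimum point, $H$ is at most the mean curvature of the level set, which is bounded, while $H=\mu$ is large.

Thus the $S_j$ lie in a compact set near which the functions $\mu$ converge smoothly. There the $E_j$ are almost minimizers of perimeter with uniform constants. By the compactness and regularity theory for such sets \cite[Part~III]{Maggi} and Schauder estimates, a subsequence of the $S_j$ converges smoothly, with multiplicity one, to an embedded sphere $\Sigma$. Its area is $4\pi/3$. Small graphs over $\Sigma$ have nonzero class in $H_2(M)$ in the first case. In the second case they have nonzero class in $H_2(M\setminus\{p\})$ and distance greater than $a$ from $p$. By Theorem~\ref{thm:area}, $\Sigma$ is extremal.
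\end{proof}

The following local splitting is due to Bray, Brendle and Neves \cite{BBN}. We recall the argument to make clear that it does not use completeness.

\begin{lemma}\label{lem:split}
An extremal sphere $\Sigma$ in an oriented three-manifold with $\Scal\ge6$ has a neighborhood isometric to $S^2(1/\sqrt3)\times(-\delta,\delta)$, with $\Sigma$ as the zero slice.
\end{lemma}

\begin{proof}
The sphere is minimal and stable. By the Gauss equation,
\[
0\ge\int_\Sigma\bigl(\Ric(\nu,\nu)+|A|^2\bigr)=\frac12\int_\Sigma\bigl(\Scal+|A|^2\bigr)-4\pi\ge0.
\]
So $A=0$ and $\Scal=6$ along $\Sigma$, and the constants are Jacobi fields. Hence $\Ric(\nu,\nu)=0$, $K=3$, and the Jacobi operator is the Laplacian. The implicit function theorem gives a local foliation by graphs $\Sigma_\tau$ of constant mean curvature $H(\tau)$, with $\Sigma_0=\Sigma$ and normal speed $\varphi>0$. Divide $H'=-\Delta\varphi-(\Ric(\nu,\nu)+|A|^2)\varphi$ by $\varphi$ and integrate:
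\begin{align*}
H'(\tau)\int_{\Sigma_\tau}\frac1\varphi
&=4\pi-\int_{\Sigma_\tau}\Bigl(\frac{|\nabla\varphi|^2}{\varphi^2}+\frac{\Scal+|A|^2+H^2}2\Bigr)\\
&\le4\pi-3\Area(\Sigma_\tau)\le0.
\end{align*}
Thus $\tau H(\tau)\le0$, so $\Area(\Sigma_\tau)\le4\pi/3$. By extremality the area is constant, so $H\equiv0$ and equality holds throughout. The leaves are totally geodesic and $\varphi$ is constant on each of them, which gives the product.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $0<a\le\conj(M,g)$ be finite. Take $S$ as in Lemma~\ref{lem:remote}, with $d(p,S)>a$. Its $a$-neighborhood misses $p$, so Theorem~\ref{thm:area} gives
\[
\frac{4a^2}\pi\le\Area(S)\le\frac{4\pi}3+\varepsilon.
\]
Letting $\varepsilon\to0$ proves that $\conj(M,g)\le\pi/\sqrt3$. The cylinder $S^2(1/\sqrt3)\times\mathbb R$ attains this value.

Conversely, suppose that $\conj(M,g)=a=\pi/\sqrt3$. Let $\Sigma$ be the sphere from Lemma~\ref{lem:extremal}, and let $\Phi:\Sigma\times\mathbb R\to M$ be its normal exponential map. By Lemma~\ref{lem:split}, $\Sigma$ is round and $\Phi^*g$ is the product metric near $\Sigma\times\{0\}$. Let $b>0$ be maximal such that this holds on $\Sigma\times[0,b)$, and suppose that $b<\infty$.

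For small $\delta$, the tensor $\Phi^*g$ is a Riemannian metric on $N=\Sigma\times(b-\delta,b+\delta)$. It agrees with the product metric to infinite order along $\Sigma_b=\Sigma\times\{b\}$. The signed distance $u$ to $\Sigma_b$ therefore satisfies $|\nabla^2u|\le4a^{-2}|u|$, after decreasing $\delta$. Along a geodesic $\gamma:[0,1]\to N$ of speed less than $a$, we get $|(u\circ\gamma)''|\le4\max|u\circ\gamma|$. Consequently
\begin{equation}\label{eq:collar}
\max|u\circ\gamma|\le2\max\{|u(\gamma(0))|,|u(\gamma(1))|\}.
\end{equation}

Let $\mathcal O$ consist of the $v\in TN$ with $|v|<a$ whose geodesic exists in $N$ up to time $1$. The exponential map is nonsingular on $\mathcal O$, because $\Phi:N\to M$ is a local isometry. Let $S\subset\{|u|<\delta/4\}$ be a graph over $\Sigma_b$, and consider a path in $S$ of length less than $a$. By Gauss's lemma, the norm of a partial lift of this path is at most its length. By \eqref{eq:collar}, the corresponding geodesics stay in $\{|u|\le\delta/2\}$. The lift thus remains in a compact subset of $\mathcal O$, and extends over the whole path.

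Since $[S]\ne0$ in $H_2(N)$, Lemma~\ref{lem:cone} gives $\Area(S)\ge4\pi/3$. So $\Sigma_b$ is extremal in $N$. Lemma~\ref{lem:split} now extends the product structure past $b$, a contradiction.

The same argument applies in the negative direction. Hence $\Phi$ is a local isometry from the complete manifold $S^2(1/\sqrt3)\times\mathbb R$, and so it is a covering. As $M$ is simply connected, $\Phi$ is an isometry.
\end{proof}

\end{document}
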